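\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hyp}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cC}{\mathcal C}\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cV}{\mathcal V}\newcommand{\cH}{\mathcal H}
\newcommand{\bM}{\mathbf M}\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}\newcommand{\x}{\mathfrak x}\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}\newcommand{\fX}{\mathfrak X}
\newcommand{\rhobar}{\overline\rho}\newcommand{\tX}{\widetilde X}\newcommand{\tK}{\widetilde K}
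\newcommand{\Iw}{\mathrm{Iw}}\newcommand{\ps}{\mathrm{ps}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Art}{Art}\DeclareMathOperator{\len}{length}

\begin{document}

\begin{abstract}
We prove that every abelian surface of $\GL_2$-type over a CM or totally real field is modular. This includes all elliptic curves, and all abelian surfaces with real multiplication by any real quadratic field. We obtain the same conclusion in every dimension when there is real multiplication by a field having a prime of norm at most $5$.

The main input is an automorphy lifting theorem in weight $0$ over CM fields. It holds for every prime $p$, including $p=2$, and the residual representation may be reducible or even unipotent.
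\end{abstract}

\title[Modularity of abelian surfaces of $\GL_2$-type]{On the modularity of abelian surfaces of $\GL_2$-type over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

An abelian variety $A$ over a number field $F$ is \emph{of $\GL_2$-type} if $\End_F(A)\otimes\Q$ contains a number field $M$ of degree $\dim A$. Its first cohomology is then a compatible system $\rho_\lambda:G_F\to\GL_2(M_\lambda)$, with Frobenius polynomials $X^2-a_vX+b_v\in M[X]$. We call $A$ \emph{modular} if it has complex multiplication over $\overline F$, or if for each embedding $M\to\C$ these are, for almost all $v$, the Hecke polynomials of a cuspidal automorphic representation of $\GL_2(\A_F)$ of parallel weight $2$. Throughout, totally real fields count as CM fields.

\begin{theorem}\label{thm:surfaces}
Every abelian surface of $\GL_2$-type over a CM field is modular.
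\end{theorem}

Taking $A=E\times E$ gives the modularity of every elliptic curve $E$ over every CM field. The theorem also covers every abelian surface whose real or quaternionic multiplication is defined over the given CM field. There is no condition on the discriminant of $M$, on the reduction of $A$, or on the Galois action on its torsion points.

Theorem~\ref{thm:surfaces} is a case of a result in arbitrary dimension. Let $M_0\subset M$ be the field generated by the numbers $a_v^2/b_v$. We call $A$ \emph{balanced} if its Lie algebra is free over $M\otimes F$. This is automatic if $M$ is totally real.

\begin{theorem}\label{thm:general}
Let $A$ be a balanced abelian variety of $\GL_2$-type over a CM field. Suppose that one of the following holds:
\begin{enumerate}
\item $M_0$ has a prime of norm $2$ or $4$;
\item $M$ is totally real and has a prime of norm $3$ or $5$.
\end{enumerate}
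Then $A$ is modular.
\end{theorem}

This also gives modular elliptic curves over fields which need not be CM.

\begin{cor}\label{cor:Fcurves}
Let $F$ be a CM field and $F'/F$ any finite solvable Galois extension. Let $E/F'$ be an elliptic curve which is isogenous over $\overline F$ to each of its conjugates over $F$. Then $E$ is modular.
\end{cor}

Over $\Q$, all abelian varieties of $\GL_2$-type are modular, by Ribet~\cite{Rib} and Khare--Wintenberger~\cite{KW}. Earlier, Shepherd-Barron--Taylor~\cite{SBT} and Ellenberg~\cite{Ell} had treated surfaces with real multiplication, over $\Q$ and over totally real fields respectively, under further hypotheses. Over imaginary CM fields, potential modularity of elliptic curves was proved in~\cite{ACC}, and Allen--Khare--Thorne~\cite{AKT} proved that a positive proportion are modular. Caraiani--Newton~\cite{CN} proved that all elliptic curves over an imaginary quadratic field $F$ are modular when $X_0(15)(F)$ is finite. A preprint of OpenAI~\cite{OAI}, which we do not use, treats all imaginary quadratic fields.

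In~\cite{CN}, the curves whose $3$-torsion and $5$-torsion are both too small for the lifting theorem are found explicitly, as points of a few modular curves. For Theorem~\ref{thm:surfaces} the corresponding exceptions lie on infinitely many Hilbert modular surfaces, so we need a lifting theorem which leaves no exceptions.

Call a continuous representation $\rho:G_F\to\GL_2(\overline\Q_p)$ \emph{admissible} if it is unramified almost everywhere, irreducible on every open subgroup, de Rham with all labelled Hodge--Tate weights $\{0,1\}$, and its Weil--Deligne representation at every finite place is pure of weight $1$. At $v\mid p$ it has one of three \emph{types}: potentially crystalline and potentially ordinary, potentially crystalline and not potentially ordinary, or not potentially crystalline.

\begin{theorem}\label{thm:lifting}
Let $F$ be a CM field, $p$ any prime, and $\cO$ the ring of integers of a finite extension of $\Q_p$. Let $\rho_1,\rho_2:G_F\to\GL_2(\cO)$ be admissible, and assume the following.
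\begin{enumerate}
\item They have the same reduction $\rhobar$, and $\rhobar(G_{F(\zeta_{p^\infty})})$ contains a non-scalar matrix.
\item They have the same type at each $v\mid p$.
\end{enumerate}
If $\rho_1$ is automorphic, then so is $\rho_2$.
\end{theorem}

Here $\rhobar$ is not semisimplified. In applications, the non-scalar condition is arranged by choosing a lattice.

The proof rests on two ideas. The first concerns Galois deformations. When $\rhobar$ is reducible, Taylor--Wiles primes need not kill the dual Selmer group. Following Skinner--Wiles~\cite{SW}, one can try a connectedness argument instead, and Dotto--Thorne~\cite{DT} do this in a patched deformation ring, for odd $p$ and totally real $F$. They make the reducible locus small using Steinberg places. We use auxiliary primes at which $\rhobar$ is trivial, and at these we add to the deformation problem a line or a commutative subalgebra in general position. A suitable mixture of the two gives the reducible locus large codimension. The patched space is then irreducible over each local component (Theorem~\ref{thm:irreducible}).

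The second idea concerns cohomology. At our auxiliary primes we cannot bound the ranks of the complexes to be patched, so the patched cohomology may not be finitely generated. However, the limit is a perfect complex over a noncommutative ring with a trace. Hattori--Stallings ranks then attach a $p$-adic integer to each component of its support (Proposition~\ref{prop:mult}). These numbers detect automorphy, and they can replace lengths in the Ihara avoidance argument of Taylor~\cite{Tay} and~\cite{ACC}.

Several other ingredients are borrowed. Patching with an ultrafilter is due to Scholze, and was used for residually reducible representations by Pan~\cite{Pan}. Sequences of primes are treated as single primes by Sweeting~\cite{Swe}, and patched Galois groups appear in~\cite{DT}. Residually trivial auxiliary primes go back to Hamblen--Ramakrishna~\cite{HR}, and we detect dual Selmer classes by characteristic polynomials as in~\cite{NT}. Our local-global compatibility theorem adapts the degree shifting of~\cite{CN} and of A'Campo--Hevesi--Thorne--Whitmore~\cite{ACHTW}.

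\begin{remark}
One expects every balanced abelian variety of $\GL_2$-type over a CM field to be modular, and we do not prove this. Theorem~\ref{thm:lifting} places no restriction on the residue field. The bounds in Theorem~\ref{thm:general} come from the construction of $\rho_1$, which uses the rationality of certain twisted moduli spaces.
\end{remark}

Section~2 collects results on the cohomology of locally symmetric spaces. Section~3 constructs the irreducible deformation spaces, and Section~4 proves local-global compatibility. We prove Theorem~\ref{thm:lifting} in Section~5 and deduce the modularity results in Section~6.

\subsection*{Notation}
We use the normalizations of~\cite{CN}. In particular, Frobenius elements are geometric, and the cyclotomic character $\epsilon$ has Hodge--Tate weight $-1$. A representation is \emph{automorphic} if it is $r_\iota(\pi)$ for a cuspidal $\pi$ which is regular algebraic of weight $0$. The coefficient field $E/\Q_p$ has integers $\cO$, uniformizer $\varpi$ and residue field $k$, and we enlarge it when necessary. Determinants are those of~\cite{Che}. We write $\Iw$ for an Iwahori subgroup and $\Iw_1$ for its pro-unipotent radical. For $F$ imaginary CM, with complex conjugation $c$, we put $f=[F^+:\Q]$ and $d=4f$.

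\section{The cohomology of locally symmetric spaces}

\subsection{Preliminaries}
Until the end of Section~4 we fix an imaginary CM field $F$ and a representation $\rhobar:G_F\to\GL_2(k)$ with eigenvalues in $k$. We also fix a finite set of places $S_p\sqcup R\sqcup\{w_0\}\sqcup S_\ell$, where $S_p$ and $S_\ell$ are the places above $p$ and above a prime $\ell$. Let $S$ be the union of this set with its complex conjugate, and put $p^h=|\mu_{p^\infty}(F)|$.

\begin{hyp}\label{hyp}\leavevmode
\begin{enumerate}
\item We have $\zeta_{2p}\in F$. The group $\rhobar(G_F)$ equals $\rhobar(G_{F(\zeta_{p^\infty})})$ and contains a non-scalar matrix.
\item The representation $\rhobar$ is everywhere unramified, and trivial at $S_p\cup R\cup\{w_0\}$. For $v\in R$ we have $q_v\equiv1\bmod p^{h+2}$.
\item We have $F_{w_0}=\Q_l$ with $l>3$ and $l\not\equiv1\bmod p^{h+1}$. The prime $\ell$ splits completely in $F$.
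\item Each rational prime which ramifies in $F$ or lies below $S$ splits in an imaginary quadratic subfield of $F$.
\item For $v\mid p$ we have $f>8[F_v:\Q_p]$, the residue field is not $\F_p$, and $G_{F_v}$ acts trivially on the $p$-torsion of some elliptic curve over $\Q_p$ with good supersingular reduction.
\end{enumerate}
\end{hyp}

Fix a non-principal ultrafilter on the positive integers $N$. Limits and the phrase ``almost all $N$'' refer to it. Let $\TT_N$ be commutative $\cO$-algebras, and let $\x$ be a prime of their ultraproduct containing $(\varpi^N)_N$. A sequence of $\TT_N$-modules is \emph{negligible} if it is killed by an element outside $\x$. Negligible sequences are closed under subquotients and extensions.

\begin{lemma}\label{lem:AR}
Let $H_N$ be $\TT_N$-modules which are finite over $\cO$. If $(H_N/\varpi^{m_N})$ is negligible for every sequence $(m_N)$, then $(H_N)$ is negligible.
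\end{lemma}
\begin{proof}
By Artin--Rees we can choose $m_N$ so that any $t_N$ killing $H_N/\varpi^{m_N}$ acts on $H_N$ as $\varpi^Nt'_N$ with $t'_N\in\TT_N$. If $(t_N)\notin\x$, then $(t_N-\varpi^Nt_N')\notin\x$.
\end{proof}

\subsection{The general linear group at non-neat level}
Let $X=\GL_2(F_\infty)/K_\infty\mathbb R_{>0}$ and $\fX=\GL_2(F)\backslash(X\times\GL_2(\A_{F,f}))$, where the finite adeles are given the discrete topology. Let $C_\bullet$ be the singular chain complex of $\fX$. For an open subgroup $K=\prod K_v$ of $\GL_2(\widehat\cO_F)$ and a smooth $\cO[K]$-module $V$ of finite cardinality, put
\[X_K=\fX/K,\qquad C(K,V)=\Hom_K(C_\bullet,V).\]
Hecke operators act on this complex. The stabilizers of $K$ on $\fX$ are finite. If they act trivially on $V$, then $C(K,V)$ computes the cohomology of the topological space $X_K$ with local coefficients $V$. Write $T_w,S_w$ for the usual Hecke operators, and $\mu\subset K$ for the central subgroup of roots of unity of $F$.

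\begin{lemma}\label{lem:eis}
There is an integer $e$, depending only on $F$, with the following property. Given $K$ and $V$, there is a finite abelian extension of $F$ such that, for almost all $w$ split in it, $(T_w-2)^e$ kills:
\begin{enumerate}
\item the boundary cohomology $H^*(\partial X_K,V)$, if $K$ is neat;
\item the kernel of $H^*(C(K,V))\to H^*(K/\mu,\Hom(C_\bullet,V))$, if $\mu\subset K$, $K_{w_0}=\Iw$ and the stabilizers act trivially on $V$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a ray class field of sufficiently divisible conductor, so that $w=(a)$ with $a$ highly congruent to $1$.

(1) The boundary fibres over locally symmetric spaces for the diagonal torus. On the Leray spectral sequence, $T_w$ acts as the sum of the translations by $\mathrm{diag}(a,1)_w$ and $\mathrm{diag}(1,a)_w$, up to a factor $q_w$ which acts as $1$. Each translation acts trivially. Indeed, it is the product of a global element, an element of the level acting trivially on the coefficients, and an element of a connected group at infinity.

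(2) This is Smith theory, as in \cite{TV} and \cite[\S5]{AKT}. Consider the spectral sequence with $E_1^{i,j}=H^j(K/\mu,\Hom(C_i,V))$. It suffices to show that $T_w=2$ on $E_2^{i,j}$ for $j>0$. The group $E_1^{i,j}$ is a product over orbits of simplices $s$ of the groups $H^j(\Gamma_s/\mu,V)$, where $\Gamma_s\subset\GL_2(F)$ is the stabilizer. Only those $s$ with $p\mid|\Gamma_s/\mu|$ contribute.

Since $\Iw_1$ is torsion-free at $w_0$, the group $\Gamma_s$ embeds in $(\F_l^\times)^2$. It is therefore abelian, and its elements of $p$-power order have eigenvalues in $\mu_{p^h}\subset F$. So $\Gamma_s$ spans a subalgebra $F\times F$ of $M_2(F)$. The Iwahori subgroup at $w_0$ orders the two factors, and the idempotents have denominator dividing $p$.

The group $\Gamma_s/\mu$ fixes two of the $q_w+1$ cosets defining $T_w$ and acts freely on the others. Free orbits contribute corestrictions from the trivial group, which vanish. By the congruence on $a$, the two fixed cosets contribute the pullbacks along $[x,g]\mapsto[b^{-1}x,g]$, for $b=(a,1)$ and $b=(1,a)$ in $F\times F$. A path from $b$ to $1$ in $(F_\infty^\times)^2$ gives a $K$-equivariant homotopy from each of these maps to the identity, on the locus where $p\mid|\Gamma_x/\mu|$.
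\end{proof}

\subsection{The unitary group}
Let $\widetilde G=U(2,2)$ over $F^+$, with Siegel parabolic $P=G\ltimes U$ and $G=\mathrm{Res}_{F/F^+}\GL_2$, as in \cite[\S2.1]{CN}. Its locally symmetric spaces $\tX_{\tK}$ have complex dimension $d$. A dominant weight $\tilde\lambda$ defines an $\cO$-local system $\cV_{\tilde\lambda}$ on them. Let $\cH_\ell$ be the spherical Hecke $\cO$-algebra of $\widetilde G(F^+\otimes\Q_\ell)\simeq\GL_4(\Q_\ell)^f$. A point of $\Spec\cH_\ell$ is \emph{generic} if in no factor two Satake parameters have ratio $\ell$.

\begin{prop}\label{prop:vanishing}
There are $\Theta_0,\Theta_1\in\cH_\ell$ which kill
\[H^i(\tX_{\tK},\cV_{\tilde\lambda}/\varpi^m)\quad\text{and}\quad H_c^{2d-i}(\tX_{\tK},\cV_{\tilde\lambda}/\varpi^m)\qquad(i<d)\]
for all $m$, all $\tilde\lambda$, and all neat $\tK$ which are hyperspecial at $\ell$. The element $\Theta_0$ vanishes at no generic $\overline\Q_p$-point, and $\Theta_1\notin\varpi\cH_\ell$.
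\end{prop}
\begin{proof}
Both properties survive taking powers and multiplying by the adjoint operator. By Poincar\'e duality it is therefore enough to treat $H_c^*$. For a Galois cover with group $\Delta$, there is a spectral sequence from $H_a(\Delta,H_c^b)$ upstairs to $H_c^{b-a}$ downstairs. So we may take constant coefficients $\cO/\varpi^m$ and shrink the level away from $\ell$. We may then replace $\tX_{\tK}$ by the Shimura variety for the similitude group, in which it is open and closed.

The main theorem of \cite[\S2]{ACHTW} provides $\Theta_0$. It is a fixed non-zero integer times a fixed power of $\prod(X_i/X_j-\ell)$, the product running over pairs of distinct Satake variables in each factor. That integer is divisible by $p$ in our situation. We construct $\Theta_1$ from the ingredients of their proof. Let $\mathcal M_{b,\infty}$ and $\mathcal M_b$ be the local Shimura varieties at $\ell$ of infinite and hyperspecial level, with their actions of $J_b$.
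\begin{itemize}
\item At infinite level at $\ell$, the complex $R\Gamma_c$ of the Shimura variety has an equivariant filtration indexed by the Newton strata $b$. The graded pieces are $R\Gamma_c(\mathcal M_{b,\infty})\otimes^{\mathbb L}_{J_b}V_b$, for complexes $V_b$ coming from Igusa varieties. The ordinary piece is parabolically induced from the partially compactly supported cohomology of the ordinary Igusa variety, and lies in degrees $\le d$. See \cite{HL} and \cite[\S2]{ACHTW}.
\item For non-ordinary $b$, the groups $H^*_c(\mathcal M_b,\Z_p)$ vanish after localization at any generic maximal ideal of $\cH_\ell$ of residue characteristic $p$ \cite[Theorem~1.1]{Kos}.
\item These groups are finitely generated representations of $J_b$ \cite[\S IX.3]{FS}.
\end{itemize}
Choose one generic maximal ideal containing $\varpi$. By the last two statements, some $\Theta$ outside this ideal kills $H_c^*(\mathcal M_b,\cO)$ for all non-ordinary $b$. A fixed power of $\Theta$ then kills $R\Gamma_c(\mathcal M_b,\cO)$ in the derived category of $J_b$.

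Now take derived coinvariants of the filtration under the hyperspecial subgroup. This recovers $R\Gamma_c$ at hyperspecial level, both globally and locally. The ordinary piece stays in degrees $\le d$, and the other pieces are killed by that power of $\Theta$. So a further fixed power of $\Theta$ serves as $\Theta_1$.
\end{proof}

\section{Deformation rings and auxiliary primes}

We use the following facts from \cite{Che,WE}. A residual determinant of a topologically finitely generated profinite group has a Noetherian deformation ring $R^\ps$. The framed representations inducing its deformations form a scheme $\mathrm{Rep}$ of finite type over $R^\ps$. The completed local rings of $\mathrm{Rep}$ at residual representations are the lifting rings, and $\mathrm{Rep}$ is a $\PGL_2$-torsor over the absolutely irreducible locus in $\Spec R^\ps$.

\subsection{Local deformation rings}\label{sec:local}
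For $v\in S$, let $R_v$ classify the lifts of $\rhobar|_{G_{F_v}}$ whose determinant is $\epsilon^{-1}$ on inertia. Put $R_S=\widehat\bigotimes_{v\in S}R_v$. Let $\chi=(\chi_v)_{v\in R}$ be characters of the groups $\cO_{F_v}^\times$, either all trivial or all of order $p^2$, and put $\chi_{w_0}=1$. Define reduced closed subschemes $Z_v^\chi\subset\Spec R_v$ as follows.
\begin{itemize}
\item If $v\mid p$, take the closure of the semistable lifts with all labelled Hodge--Tate weights $\{0,1\}$ \cite{Kis08}.
\item If $v\in R\cup\{w_0\}$, take the locus where inertia has the same characteristic polynomials as $(\chi_v\oplus\chi_v^{-1})\circ\Art^{-1}$.
\item Otherwise, take the unramified locus.
\end{itemize}
Each is the completion of a conjugation-invariant closed subset $Z_v^{\chi,\mathrm{alg}}$ of the local scheme $\mathrm{Rep}$. At $p$ this holds because the semistable locus is Zariski closed in $\mathrm{Rep}[1/p]$ \cite{WE}. Let $Z^\chi\subset\Spec R_S$ be the product of the $Z_v^\chi$.

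\begin{lemma}\label{lem:local}
Let $\chi$ be non-trivial.
\begin{enumerate}
\item All components of $Z^1$ and $Z^\chi$ are $\cO$-flat of dimension $1+4|S|+2f$. The components $Z^\chi_\tau$ of $Z^\chi$ are indexed by the choice $\tau$ of a type at each $v\mid p$ and of ``unramified'' or ``Steinberg'' at $w_0$. The components $Z^1_{\tau,\eta}$ of $Z^1$ are indexed by $\tau$ and a choice $\eta$ of ``unramified'' or ``Steinberg'' at each $v\in R$. Pure characteristic $0$ points of $Z^1$ are regular.
\item Suppose that cycles $\sum m_{\tau,\eta}[Z^1_{\tau,\eta}]$ and $\sum m_\tau[Z_\tau^\chi]$, with coefficients in $\Z_p$, have the same intersection with $\varpi=0$. Then $m_{\tau,\eta}\ne0$ if and only if $m_\tau\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $v\mid p$. The semistable ring is equidimensional of dimension $5+[F_v:\Q_p]$ \cite{Kis08}. The crystalline lifts of the trivial representation form one ordinary and one non-ordinary component. For odd $p$ this is due to Kisin and Gee, see \cite[Corollary~2.5.16]{Kis09a} and \cite[Proposition~2.3]{Gee}. For $p=2$ see \cite[\S\S2.3--2.4]{Kis09b}. Unramified twisting passes between fixed and variable determinant. The non-crystalline lifts are unramified twists of extensions of $\epsilon^{-1}$ by $1$. These are parametrized by a line, an unramified character and a Kummer cocycle, so they form one more component.

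We claim that the three special fibres are linearly independent as cycles. Multiply the Kummer cocycle of a uniformizer by $t$. This gives a $k[[t]]$-point of the third component which, by Fontaine's ramification bound \cite{Fon}, is not finite flat modulo $t^2$. So it lies on neither crystalline component.

On the special fibres of the two ordinary components, inertia acts unipotently. It remains to find a point of the non-ordinary special fibre where it does not. Let $\bar r$ be the absolutely irreducible representation of $G_{\Q_p}$ from Hypothesis~\ref{hyp}(5). The special fibre of its Barsotti--Tate deformation ring has dimension $2$, and the twists of $\bar r$ form a subset of dimension $1$. Take a point $r$ over a local field outside this subset. Its restriction to $G_{F_v}$ lies on the non-ordinary component. If an open subgroup of inertia acted unipotently, then by irreducibility inertia would have finite image. Then $r$ would have finite projective image and be a twist of $\bar r$. This proves the claim.

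At $v\in R\cup\{w_0\}$ we recall the argument of \cite{Tay}. A lift is a pair $(\phi,\sigma)$ satisfying the tame relation, and every geometric point of $Z_v^\chi$ has a stable line. For trivial $\chi_v$ there are the unramified and Steinberg components, the latter being the image of a smooth family over $\mathbb P^1$. Their special fibres are irreducible and distinct. Together they form the locus of commuting pairs with $\sigma$ unipotent.

For non-trivial $\chi_v$, let $\zeta^{\pm1}$ be the eigenvalues of $\sigma$, and add the choice of a stable line on which $\sigma$ acts by $\zeta$. In an adapted basis the relation reads
\[(\phi_{11}-\phi_{22})\sigma_{12}=(\zeta-\zeta^{-1})\phi_{12}.\]
This defines a normal $\cO$-flat scheme. It is proper and surjective over $Z_v^\chi$, with connected closed fibre $\mathbb P^1$. So $Z_v^\chi$ is irreducible of dimension $5$, and its special fibre has the same support as that of $Z_v^1$.

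Pure points are generic, hence regular \cite[Theorem~D]{All}. Taking products gives (1). The special fibre cycle of a product is the product of the special fibre cycles \cite[\S2.2]{EG}. By linear independence at $S_p\cup\{w_0\}$, the equality in (2) therefore holds for each $\tau$ separately, as an equality of cycles on the product over $R$. There the special fibres for different $\eta$ have no common component, and their union is the special fibre for $\chi$. This gives (2).
\end{proof}

\subsection{Auxiliary primes}\label{sec:aux}
An \emph{auxiliary prime} is a sequence $q=(q_N)$ of places outside $S$, of degree one and lying over primes unramified in $F$, whose norms tend to $1$ in $\Z_p$. Let $Q$ be a finite set of auxiliary primes. Let $G_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\rhobar,\rhobar^c)$ unramified outside $S\cup Q_N$. The $G_N$ have a bounded number of generators. So there is a topologically finitely generated profinite group $\Gamma_Q$ such that, functorially in a finite group $H$, the set $\Hom(\Gamma_Q,H)$ is the ultraproduct of the sets $\Hom(G_N,H)$.

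Every sequence in $G_F$ has a limit in $\Gamma_Q$, and every element is such a limit. The representations $\rhobar$ and $\epsilon$ are defined on $\Gamma_Q$, and $G_{F_v}$ maps to $\Gamma_Q$ for $v\in S$. For $q\in Q$, Frobenius lifts and generators of tame inertia have commuting limits $\phi_q$ and $\sigma_q$. Killing $\sigma_q$ gives $\Gamma_{Q\setminus\{q\}}$. By Chebotarev's theorem, every element of $\ker\epsilon$ is the image of $\phi_q$ for some new auxiliary prime $q$. We always give new primes new residue characteristics. Global duality for a finite $\Gamma_Q$-module is obtained by applying it for almost all $N$.

There are at most two $\rhobar$-stable lines in $k^2$. Fix a line $L_0\subset\F_p^2$ which is not stable, and a nilpotent $N_0\in M_2(\F_p)$ with kernel $L_0$. We use sets $Q=Q_r\sqcup Q_b\sqcup Q_t$ with three kinds of primes, and \emph{decorated} lifts $r:\Gamma_Q\to\GL_2(B)$ of $\rhobar$.
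\begin{itemize}
\item For $q\in Q_r$, the matrix $\rhobar(\phi_q)$ is non-scalar and there is no decoration. We call $q$ \emph{regular}. Here $r(\sigma_q)\in B\oplus Br(\phi_q)$. So the local problem is smooth, and two equations cut out its unramified locus.
\item For $q\in Q_b$, we have $\rhobar(\phi_q)=1$. The decoration is a direct summand of $B^2$ lifting $L_0$ and stable under $r(\phi_q)$ and $r(\sigma_q)$.
\item For $q\in Q_t$, we have $\rhobar(\phi_q)=1$. The decoration is a subalgebra $B\oplus BY$, with $Y$ lifting $N_0$, which contains $r(\phi_q)$ and $r(\sigma_q)$.
\end{itemize}
The decorated local lifting ring $R_q$ has relative dimension $6$ over $\cO$. It is formally smooth for $q\in Q_t$. For $q\in Q_b$ it is defined by one equation of the form $x_1x_2=x_3x_4$, and it is smooth where $r(\phi_q)$ has distinct eigenvalues.

Put $T=S\cup Q_b\cup Q_t$ and $\Lambda_Q=\widehat\bigotimes_{v\in T}R_v$. Let $R_Q$ classify decorated lifts with determinant $\epsilon^{-1}$ on inertia at $S$, together with a change of basis in $1+M_2(\m_B)$ at each place of $T$. We do not divide by conjugation. Then $R_Q$ is a $\Lambda_Q$-algebra. Put
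\[e_Q=2|Q_r|+4-4f,\qquad \delta_Q=e_Q+6|Q_b\cup Q_t|.\]
For $y\in\Spec R_Q$, let $t_Q(y)$ be the dimension of the fibre of $\widehat\Omega_{R_Q/\Lambda_Q}$ at $y$. Adding a regular prime does not increase $t_Q(y)-e_Q$.

Let $\Gamma'=\ker\rhobar\cap\ker\epsilon\subset\Gamma_Q$. We call $y$ \emph{degenerate} if its representation is not absolutely irreducible on $\Gamma'$. This is a closed condition. We also consider the condition
\begin{equation}\label{eq:star}
\text{every character $\Gamma_Q\to\F_p$ which is locally trivial at $Q_r$ factors through $\epsilon$.}
\end{equation}
The elements of $\ker\epsilon$ with non-scalar image under $\rhobar$ generate $\ker\epsilon$, so \eqref{eq:star} can be achieved by adding regular primes.

\begin{lemma}\label{lem:smooth}\leavevmode
\begin{enumerate}
\item The ring $R_Q$ is a quotient of $\Lambda_Q[[x_1,\dots,x_g]]$ by $s$ equations, with $g-s\ge e_Q-4$.
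\item Let $y$ be a non-degenerate prime of dimension one. Then $t_Q(y)\ge e_Q$. If the inequality is strict, there is a non-empty open subset of $\ker\epsilon$ such that a prime with Frobenius in this subset is regular, and adding it decreases $t_Q(y)-e_Q$.
\item Let $y$ be as in (2), with $t_Q(y)=e_Q$. Suppose that $y$ has characteristic $0$ or that \eqref{eq:star} holds. Then $\Lambda_Q\to R_Q$ is a regular morphism near $y$, of relative dimension $e_Q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a module $V$, let $H^1_\perp(V)\subset H^1(\Gamma_Q,V^\vee(1))$ consist of the classes which are locally trivial at $Q_r$. Consider a square-zero extension of Artinian $\Lambda_Q$-algebras with kernel $J$. Local lifts along it are prescribed at $T$ and exist at $Q_r$. By Poitou--Tate duality, the obstruction to lifting a point $r$ therefore lies in the dual of $H^1_\perp(\ad r\otimes J)$.

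Let $y$ be the closed point or a prime of dimension one, with residue field $\kappa$. The Greenberg--Wiles formula gives
\begin{equation}\label{eq:GW}
t_Q(y)=e_Q+\dim H^1_\perp(\ad r)-\dim H^0(\Gamma_Q,\ad r(1)).
\end{equation}
Here each regular prime contributes $2$, each infinite place contributes $-4$, and the terms at $T$ cancel against the framings. When $\kappa$ is a local field, apply the formula to the finite quotients of $\cO_\kappa$ and pass to the limit. At the closed point we obtain (1).

(2) Since $r$ is absolutely irreducible on $\ker\epsilon$, the classes which vanish on $\ker\epsilon$ form the space $H^1(\epsilon(\Gamma_Q),\kappa(1))$. It lies in $H^1_\perp$. As $\epsilon(\Gamma_Q)\simeq\Z_p$, it has the same dimension as $H^0(\Gamma_Q,\ad r(1))$, namely $0$ in characteristic $0$ and $1$ in characteristic $p$. So $t_Q(y)\ge e_Q$, and strict inequality gives $\xi\in H^1_\perp$ which is non-zero on $\ker\epsilon$.

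The first-order deformation $(1+\varepsilon\xi)r$ of $r|_{\ker\epsilon}$ then has non-constant trace. We claim that it has non-constant characteristic polynomial at some $g\in\ker\epsilon$ with $\rhobar(g)$ non-scalar. Suppose not. Since $r(\Gamma')$ spans $M_2(\kappa)$, we can find such an element $g$ with $\tr r(g)\ne0$. For $z\in\ker\epsilon$ with $\rhobar(z)$ scalar, the identity
\[\tr(z)\tr(g)=\tr(zg)+\det(g)\tr(zg^{-1})\]
shows that the trace of $z$ is constant too. This is a contradiction. The elements given by the claim form an open set, and a prime with such a Frobenius removes $\xi$ from $H^1_\perp$.

(3) Let $I$ be the ideal of equations in (1). Obstruction classes embed the cokernel of $\mathrm{Der}_{\Lambda_Q}(\Lambda_Q[[x]],J)\to\Hom(I,J)$ in the dual of $H^1_\perp(\ad r\otimes J)$. Passing to the limit over finite quotients of $\cO_\kappa$ and inverting a uniformizer, the same holds for $J=\kappa$. If this cokernel is zero, then near $y$ the ideal $I$ is generated by elements with independent differentials, and (3) follows. In characteristic $0$ we have $H^1_\perp=0$.

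In characteristic $p$, the space $H^1_\perp$ is spanned by a scalar class. This class pairs with an obstruction through its trace, which is the obstruction to lifting the determinant. So it suffices to show that determinants always lift.

Let $Y$ be the maximal abelian pro-$p$ quotient of $\Gamma_Q$ unramified at $S$. Its inertia groups at $Q$ generate the quotient of $\Z_p^Q$ by the image of the global units. Roots of unity have trivial image in the limit, so $Y$ has rank at least $|Q|-f+1$. By \eqref{eq:star} and the Greenberg--Wiles formula, the quotient of $Y$ by the local groups at $T$ has $1+|Q_r|-|T|-f$ generators. These local groups supply $|S|+2|Q_b\cup Q_t|$ more, for a total of $|Q|-f+1$. Hence $Y$ is free, and the local generators are part of a basis. A character of $Y$ therefore lifts with any prescribed restrictions at $T$.
\end{proof}

\subsection{An irreducibility theorem}
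Fix a set $Q_0$ of regular primes and two $\cO$-points $r_1,r_2$ of $R_{Q_0}$. Assume that
\begin{equation}\label{eq:big}
(r_1\times r_2)(\ker\epsilon)\text{ contains an open subgroup of }\SL_2(\Z_p)\times\SL_2(\Z_p).
\end{equation}
Call $Q\supset Q_0$ \emph{adapted} if $r_1$ and $r_2$ admit decorations, and each $r_i(\phi_q)$ with $q\in Q\setminus Q_0$ has distinct eigenvalues. For a new regular prime this is an open dense condition on its Frobenius.

\begin{prop}\label{prop:degenerate}
There is an adapted $Q$ for which the degenerate locus in $\Spec R_Q$ has dimension less than $\delta_Q-5$.
\end{prop}
\begin{proof}
Let $n$ be large. Below, $O(1)$ and the word ``bounded'' refer to bounds independent of $n$. Write $n_r,n_b,n_t$ for the sizes of $Q_r,Q_b,Q_t$. Form $Q_r$ by adding to $Q_0$, for each non-scalar element of $\rhobar(G_F)$, $n$ primes with that residual Frobenius. If $\rhobar$ is irreducible, take $Q=Q_r$. Otherwise we choose $Q_b$ and $Q_t$ as follows.

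Choose $Y\in M_2(\Z_p)$ lifting $N_0$, with trace zero and distinct eigenvalues in $\Z_p$. By \eqref{eq:big} there is $g_0\in\ker\epsilon$ with $r_1(g_0)=r_2(g_0)=\exp(p^aY)$, for some large $a$. At each stage, let $H$ be the kernel of $r_1\times r_2\times\epsilon$ on the current group $\Gamma_Q$. All new Frobenius elements will lie in $g_0H$, so $Q$ will be adapted.

For a stable line $L$, put $\fd=\Hom(k^2,L)\subset\ad\rhobar$. The algebra of matrices preserving $L$ is $k\oplus\fd$. Let $\fd_0\subset\fd$ be the line of maps which kill $L_0$. It is not Galois stable. If $\xi$ is a cocycle with values in $\fd$, then $\xi|_H$ is a homomorphism whose image spans a stable subspace. The cocycles which vanish on $H$ form a space of bounded dimension, since $\Gamma_Q/H$ is a fixed $p$-adic Lie group.

\emph{Choice of $Q_b$.} Let $V_L$ be the space of $\xi\in Z^1(\Gamma_{Q_r},\fd)$ with $\xi(\phi_q)\in\fd_0$ for all $q\in Q_b$ chosen so far. Initially $\dim V_L\le n_r+O(1)$, because at a regular prime $\xi(\sigma_q)$ lies in the line $\fd^{\phi_q}$.

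If $\dim V_L$ exceeds a suitable bound, some $\xi\in V_L$ has $\xi(g_0)=0$ and $\xi(H)\ne0$. Then $\xi(H)\not\subset\fd_0$. A group is not a union of two proper subgroups, so one prime with Frobenius in $g_0H$ decreases $\dim V_L$ for every such $L$. We repeat this until all the $V_L$ have bounded dimension. Then
\[n_b\le n_r+O(1).\]

\emph{Choice of $Q_t$.} Let $W_L$ be the space of $\xi\in Z^1(\Gamma_{Q_r\cup Q_b},\fd)$ with $\xi(\phi_q),\xi(\sigma_q)\in\fd_0$ for $q\in Q_b$, and $\xi(\phi_q)=0$ for all $q\in Q_t$ chosen so far. Its elements unramified at $Q_b$ lie in $V_L$, so initially $\dim W_L\le n_b+O(1)$.

Suppose that $\dim W_L$ exceeds a suitable bound. Let $W'\subset W_L$ be defined by $\xi(g_0)=0$, and consider the evaluation homomorphism $H\to\Hom(W',\fd)$. Its image has at least $8$ elements. We claim that the $k$-span of the image contains a map of rank $2$.

Otherwise its non-zero elements have a common kernel of codimension one, or a common image line. The first is impossible, because few cocycles vanish on $H$. In the second case the line is stable. But some $\xi\in W'$ is ramified at some $q\in Q_b$, and $\sigma_q\in H$, so the line is $\fd_0$. This contradiction proves the claim.

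Thus some $2\times2$ minor is a non-zero function on the image of $H$, and it is polynomial of degree at most $2$ over $\F_p$. Such a function is non-zero on at least a quarter of its domain. So evaluation has rank $2$ on a subset of $H$ of measure at least $1/4$, and rank $0$ on a subset of measure at most $1/8$. One prime can therefore decrease $\dim W_L$ by $2$, while decreasing it by at least $1$ for the other stable line, if there is one and its space is still large. Alternating between the lines, two primes decrease each large $\dim W_L$ by at least $3$. So we can make all the $W_L$ bounded, with
\begin{equation}\label{eq:nt}
n_t\le\tfrac23n_r+O(1).
\end{equation}

\emph{The dimension count.} We discard the framings and the determinant condition, and call the resulting locus $\mathcal D$. We must show that $2|Q|-\dim\mathcal D$ tends to infinity with $n$.

Let $\Gamma''$ be the intersection of $\ker\rhobar$ with all subgroups of index $2$ containing $\Gamma'$. Choose a bounded number of elements $\gamma_j$ which represent $\Gamma_Q/\Gamma''$ and topologically generate $\Gamma_Q/\Gamma'$. Imposing the equations $\varpi=0$ and $r(\gamma_j)=\rhobar(\gamma_j)$ lowers $\dim\mathcal D$ by $O(1)$. Let $\Spec B$ be a reduced irreducible component of what remains. By Clifford theory, its generic representation $r$ falls into one of three cases.

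(a) \emph{$r$ is absolutely reducible.} Its image contains that of $\rhobar$, so it preserves a constant stable line $L$. A tangent vector to $\Spec B$ consists of a homomorphism $\Gamma_Q\to k$, a cocycle with values in $\fd$, and variations of the decorations. The cocycle has values in $\fd_0$ at $Q_b$. It vanishes at $Q_t$, because $N_0$ does not preserve $L$. So it lies in $W_L$, and
\[\dim B\le|Q|+n_b+2n_t+O(1)=2|Q|-n_r+n_t+O(1).\]

(b) \emph{$r(\Gamma')$ is scalar.} Then $r$ is a twist of $\rhobar$ by a character, and the same bound holds.

(c) \emph{$r$ is irreducible and induced from a character $\theta$ of a subgroup $\Gamma_2\supset\Gamma'$ of index $2$.} After a finite extension of $B$, the values of $\theta$ generate a complete subring $B_0$. Its dimension is at most $O(1)$ plus the sum of the ranks of the images under $\theta$ of the inertia groups above each $q\in Q$. Such a rank is at most $2$. It is at most $1$ if $\phi_q\notin\Gamma_2$ or $r(\sigma_q)$ is scalar.

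The matrix entries of $r$ have transcendence degree at most $3$ over $B_0$. The decoration at $q$ is algebraic over these, unless $r$ is scalar at $q$. By the dimension formula, a prime therefore contributes at most $2$ to $\dim B$ if it lies in $Q_r\cup Q_b$, and at most $3$ if it lies in $Q_t$. It contributes at most $1$ if it is regular and $\phi_q\notin\Gamma_2$. If there are $n'$ primes of this last kind, then
\[\dim B\le2|Q|-n'+n_t+O(1).\]

The equations $r(\gamma_j)=\rhobar(\gamma_j)$ show that $\rhobar(g)$ is semisimple for $g\in\Gamma_2$, and non-scalar of trace zero for $g\notin\Gamma_2$. Hence $\ker\rhobar\subset\Gamma_2$ and $n'\ge n$. If $\rhobar$ is reducible, its two diagonal characters then agree on $\Gamma_2$. So $\rhobar(\Gamma_2)$ is scalar and $n'=n_r$.

In all cases, \eqref{eq:nt} gives $\dim B\le2|Q|-n/3+O(1)$.
\end{proof}

\begin{theorem}\label{thm:irreducible}
There are an adapted $Q$ and an open set $\mathcal U\subset\Spec R_Q$ of non-degenerate points, containing $r_1$ and $r_2$, with the following properties.
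\begin{enumerate}
\item The morphism $\mathcal U\to\Spec\Lambda_Q$ is regular, of relative dimension $e_Q$.
\item For every prime $\fa$ of $R_S$, the space $\Spec R_Q/\fa R_Q$ is irreducible and meets $\mathcal U$.
\end{enumerate}
\end{theorem}
\begin{proof}
Start with $Q$ from Proposition~\ref{prop:degenerate}. Let $\mathcal S_Q$ be the closed set of points which are degenerate or have $t_Q>e_Q$. When a regular prime is added, $\delta_Q$ increases by $2$, and the old spectrum is cut out of the new one by two equations. So $\dim\mathcal S_Q-\delta_Q$ does not increase, and the bound on the degenerate locus persists.

Suppose $\dim\mathcal S_Q\ge\delta_Q-5$. Choose a non-degenerate prime of dimension one on each component of $\mathcal S_Q$ of maximal dimension. By Lemma~\ref{lem:smooth}(2), we can add regular primes until these points leave $\mathcal S_Q$. This strictly decreases $\dim\mathcal S_Q-\delta_Q$. So we can achieve $\dim\mathcal S_Q<\delta_Q-5$. Adding more regular primes, we also achieve \eqref{eq:star} and $r_1,r_2\notin\mathcal S_Q$.

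Let $\mathcal U$ be the complement of $\mathcal S_Q$. Each of its points specializes to a prime of dimension one in $\mathcal U$, so Lemma~\ref{lem:smooth}(3) gives (1).

The ring $\Lambda_Q/\fa\Lambda_Q$ is a domain. Let $\Lambda'$ be its normalization and put $R'=R_Q\otimes_{\Lambda_Q}\Lambda'$. We use Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}. If a complete local domain of dimension $a$ is cut by $s$ equations, the result stays connected after removing any closed set of dimension less than $a-s-1$. By Lemma~\ref{lem:smooth}(1), every component of $\Spec R'$ has dimension at least $\delta_Q-4$, and the preimage of $\mathcal U$ is dense and connected. That preimage is normal by (1), so it is irreducible. This proves (2).
\end{proof}

\section{Local-global compatibility}

\subsection{The statement}
Let $Q$ be a set of auxiliary primes, and put $\Sigma=S\cup Q\cup Q^c$ and $\Gamma=\Gamma_{Q\cup Q^c}$. Complex conjugation acts on $\Gamma$. Let $R^\ps_\Sigma$ be the deformation ring of the determinant of $\rhobar$ on $\Gamma$. A point of $\Spec R_\Sigma^\ps$, with associated semisimple representation $r$, is \emph{good} if the following two conditions hold.
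\begin{itemize}
\item Some $g$ in the closed commutator subgroup of $\Gamma$ has $\tr r(g)\ne2$ and $\tr r^c(g)\ne2$.
\item One of $\Theta_0,\Theta_1$ is non-zero at the Satake parameters given by $r\oplus r^{c,\vee}\epsilon^{-3}$ on fixed Frobenius lifts above $\ell$.
\end{itemize}
Goodness is an open condition, and implies absolute irreducibility. The first condition holds if $r$ is irreducible with infinite projective image. Indeed, both traces are then non-constant on the identity component of the Zariski closure of the commutator subgroup of $(r\times r^c)(\Gamma)$.

Let $K_N$ be neat levels which are $\Iw$ at $S_p$, and maximal at $S_\ell$ and outside $\Sigma_N$. At each other place of $\Sigma$ they are maximal, $\Iw$ or $\Iw_1$. Fix $w\in\Sigma\setminus S_\ell$. Let $\TT_N^0$ be generated by $S_w$ and by the $T_v,S_v$ with $v\in S_\ell$ or $v\notin\Sigma_N$. If $w\nmid p$ and $K_w$ is not maximal, form $\TT_N$ by adjoining the diamond operators $\langle a,b\rangle$ at $w$, and also $U_w=[\Iw\,\mathrm{diag}(1,\varpi_w)\,\Iw]$ if $K_w=\Iw$. Otherwise put $\TT_N=\TT_N^0$.

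Let $B$ be a quotient domain of $R_\Sigma^\ps$ whose determinant is unramified at $\ell$. Modulo each power of $\m_B$, it gives a determinant of $G_F$ for almost all $N$. The formulas $T_v\mapsto\tr(\Frob_v)$ and $S_v\mapsto(\epsilon\det)(\Art\varpi_v)$ then define a surjection from the ultraproduct of the $\TT_N^0$ onto $B$. Let $\x$ be a prime of the ultraproduct of the $\TT_N$ lying over its kernel. Let $r$ be the associated representation over an algebraic closure of the residue field of $\x$.

\begin{theorem}\label{thm:lgc}
Suppose that $r$ is good, and that $H^*(X_{K_N},\cO/\varpi^{m_N})$ is not negligible for some $(m_N)$.
\begin{enumerate}
\item If $w\mid p$, then $r|_{G_{F_w}}$ lies in $Z_w^{1,\mathrm{alg}}$.
\item If $K_w$ is maximal, then $r$ is unramified at $w$.
\item Otherwise, an inertia element $\sigma$ at $w$ has characteristic polynomial $(X-\langle a,1\rangle)(X-\langle1,a\rangle)$, where $a=\Art^{-1}\sigma$. If $K_w=\Iw$, then $U_w$ is an eigenvalue of $r(\Frob_w)$.
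\end{enumerate}
\end{theorem}

The rest of this section proves the theorem. We usually omit $N$ from the notation.

We begin with a twist. Let $k_0$ be the current residue field, and let $\zeta$ be a root of unity of odd prime order not dividing $p|k_0^\times|$. By Grunwald--Wang there are characters $\theta_N$ of this order, unramified at $\Sigma_N$, with $\theta(\Frob_w)=\zeta$ and trivial at $w^c$ and $S_\ell$. We may take them ramified only at primes of degree one over primes unramified in $F$. Shrinking the level there by an index prime to $p$, multiplication by $\theta\circ\det$ twists the Hecke action on cohomology. So we may replace $r$ by $r\otimes\theta$. It is still good. The residual eigenvalues of $\Frob_w$ now lie in $\zeta k_0^\times$ for $r$, and in $k_0^\times$ for $r^{c,\vee}\epsilon^{-3}$.

\subsection{Degree shifting}
Let $\bar w$ be the place of $F^+$ below $w$. Choose a $p$-adic place $\bar v\ne\bar w$ of $F^+$, and let $\Pi$ be the set of $p$-adic places other than $\bar v$ and $\bar w$. By Hypothesis~\ref{hyp}(5), the free $\Z_p$-module $U_\Pi=\prod_{\bar u\in\Pi}U(\cO_{F^+_{\bar u}})$ has rank at least $d-f+1$.

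Consider all sequences of levels $K'$ obtained by shrinking $K$ at $\Pi\cup\{\bar v\}$. Consider also all sequences of finite $\cO$-modules $V$ on which $K'$ acts continuously through these places. Let $i$ be the largest degree in which some $H^i(X_{K'},V)$ is not negligible.

We have $i\ge f-1$. To see this, note that the centre at infinity makes $X_K$ a principal bundle under a compact torus of dimension $f-1$, compatibly with Hecke correspondences. Let $a$ be the largest degree in which the cohomology of the base with coefficients $\cO/\varpi^m$ is not negligible. Then the term $E_2^{a,f-1}$ of the Leray spectral sequence survives, up to negligible modules.

By maximality of $i$, the functor $H^i$ is right exact up to negligible modules. By Lemma~\ref{lem:AR}, the degree $i$ is attained by some $V$ killed by a power $\varpi^m$. Such a $V$ is a quotient of a sum of modules induced from $\cO/\varpi^m$ at any sufficiently small level. So $H^i(X_{K'},\cO/\varpi^m)$ is not negligible for all sufficiently small $K'$.

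Choose $\tilde\lambda$ to be zero except at one embedding above $\bar v$. There we require the six differences between the entries of $\tilde\lambda+(3,2,1,0)$ to be distinct. We use two local facts from \cite[Corollary~4.1.9 and Lemma~2.3.18]{CN} and their proofs.
\begin{itemize}
\item The complex $R\Gamma(U(\cO_{F^+_{\bar v}}),\cV_{\tilde\lambda})$ has a non-zero lattice $\cV_\lambda$, in degree $0$, as an equivariant direct summand.
\item For $K'$ small enough, $R\Gamma(U_\Pi,\cO/\varpi^m)$ is equivariantly the sum of its shifted cohomology groups, on which $K'$ acts trivially.
\end{itemize}
Take $K'$ this small, and acting trivially on $\cV_\lambda/\varpi^m$. Put $j=d-i$, so that $0\le j\le\rk U_\Pi$. Reduction and the splitting give a map
\begin{equation}\label{eq:shift}
H^d(X_{K'},\cV_\lambda\otimes R\Gamma(U_\Pi,\cO))\longrightarrow H^i(X_{K'},\cV_\lambda\otimes H^j(U_\Pi,\cO/\varpi^m)).
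\end{equation}
The target is not negligible. After precomposition with the map from $\tau_{\le j}R\Gamma(U_\Pi,\cO)$, the map \eqref{eq:shift} is the edge map to $H^i(X_{K'},\cV_\lambda\otimes H^j(U_\Pi,\cO))$ followed by reduction. Both have negligible cokernel, by maximality of $i$. So the source of \eqref{eq:shift} is not negligible.

\subsection{Passage to cusp forms}
Choose $\tK$ with $\tK\cap P=K'\ltimes K_U$, where $K_U$ is the full group of integral points at $p$, and with $\tK$ hyperspecial at the unramified places. It can be taken neat, since $K'$ is arbitrarily small at $\bar v$. At $\bar w$, identify $\widetilde G$ with $\GL_4(F_w)$ so that $\GL_2(F_w)$ is the lower right block, and take
\[\tK_{\bar w}=\overline U(\varpi_w\cO_{F_w})\cdot(K_{w^c}\times K_w)\cdot U(\cO_{F_w}).\]
Each of our operators at $w$ is given by a matrix $\mathrm{diag}(a,b)$ with $0\le w(a)\le w(b)$. We match it with $[\tK t\tK]$, where $t=\mathrm{diag}(1,1,a,b)$. These operators commute. Together with the unnormalized Satake transform at unramified places, this maps a Hecke algebra $\widetilde\TT_N$ for $\widetilde G$ to $\TT_N$. We pull $\x$ back along this map. Its Hecke polynomials $\widetilde P_v(X)$ are then those of $r\oplus r^{c,\vee}\epsilon^{-3}$ \cite[Proposition~2.1.14]{CN}.

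Let $Y$ be the open and closed part of the Siegel boundary stratum given by the identity double coset. It is a torus bundle over $X_{K'}$, and
\[R\Gamma(Y,\cV_{\tilde\lambda})=R\Gamma\big(X_{K'},R\Gamma(U(\cO_{F^+}\otimes\Z_p),\cV_{\tilde\lambda})\big),\]
see \cite[\S4.1]{CN}. By the K\"unneth formula, the source of \eqref{eq:shift} is a direct summand $H$ of $H^d(Y,\cV_{\tilde\lambda})$. If $w\mid p$, we use here the summand $H^0$ of the cohomology of $U(\cO_{F_w})$.

Extension by zero from $H$ to the whole stratum is $\widetilde\TT$-equivariant. At $\bar w$, the inclusion $\tK t^{-1}\tK\subset P\tK$ shows that support in $P\tK$ is preserved. The cosets in $\tK t\tK$ have representatives $k\bar ut$, with $k$ running over the representatives for the Levi operator and $\bar u\in\overline U$. Only those with $\bar u=1$ lie in $P\tK$. So $[\tK t\tK]$ acts on $H$ as the Levi operator.

Take $g$ as in the definition of goodness. Choose primes $v_N$ of degree one, with Frobenius tending to $g$, which split in any prescribed abelian extensions. Then $T_v-2$ and $\widetilde P_v(1)$ lie outside $\x$. By Lemmas~\ref{lem:eis}(1) and~\ref{lem:AR}, the boundary cohomology of $Y$ is negligible. So the submodule of $H$ coming from $H_c^d(Y,\cV_{\tilde\lambda})$ is not negligible. Since $Y$ is open in $\partial\tX_{\tK}$, this submodule lies in the image of $H^d(\partial\tX_{\tK},\cV_{\tilde\lambda})$.

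By Proposition~\ref{prop:vanishing}, the group $H_c^{d+1}(\tX_{\tK},\cV_{\tilde\lambda})$ and the torsion in $H^d(\tX_{\tK},\cV_{\tilde\lambda})$ are negligible. Hence $H^d(\tX_{\tK},\cV_{\tilde\lambda})[1/p]$ is not negligible.

Decompose this space by cuspidal support using Franke's theorem, as in the proof of \cite[Theorem~2.4.11]{ACC}. Cusp forms on the Siegel Levi do not contribute, since their infinitesimal characters would violate Clozel's purity lemma by the choice of $\tilde\lambda$. The other proper Levi subgroups have a factor $\mathrm{Res}_{F/F^+}\GL_1$. For each of the finitely many resulting eigensystems, there is therefore a $p$-adic character $\psi$ of $G_F$ with $\widetilde P_v(\psi(\Frob_v))=0$.

Choose $v_N$ as above, with all $\psi(\Frob_{v_N})$ very close to $1$. Then $\widetilde P_{v_N}(1)$ is divisible by $\varpi^N$ in the reduced unramified Hecke algebra of the non-cuspidal part. The nilradical has bounded exponent, as Franke's filtration has bounded length. So the non-cuspidal part is negligible, and \emph{the cuspidal part is not}.

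The spaces $\pi_{\bar w}^{\tK_{\bar w}}$ have bounded dimension, so the cuspidal Hecke algebra also has nilradical of bounded exponent. Let $\widetilde B_N$ be its reduced quotient, localized at the maximal ideal given by $\m_B$ in the subalgebra generated by $S_w$ and the unramified operators. Then $\x$ comes from a prime of the ultraproduct of the $\widetilde B_N$.

\subsection{The end of the proof of Theorem~\ref{thm:lgc}}
A $\overline\Q_p$-point of $\widetilde B_N$ comes from a cuspidal representation $\pi$ of $\widetilde G$. It has a Galois representation $r_\pi$ of dimension $4$, which is de Rham of the expected weights and satisfies local-global compatibility at $w$ \cite[Theorem~2.1.19]{CN}. The eigenvalue of $S_w$ is a unit. By the theory of Jacquet modules, the eigenvalues at $w$ therefore occur in $\pi_2^{K_w}$, for an irreducible subquotient $\pi_1\boxtimes\pi_2$ of $\delta_P\otimes(\pi_{\bar w})_{\overline U}$. Two of the four Frobenius eigenvalues of $\mathrm{WD}(r_\pi|_{G_{F_w}})$ are those of $\mathrm{rec}^T(\pi_2)$, and their product is $q_wS_w$.

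The residual characteristic polynomial of $\Frob_w$ on $r_\pi$ has two roots in $\zeta k_0^\times$ and two in $k_0^\times$. By Hensel's lemma there is a polynomial $e$ in $\Frob_w$, with coefficients in the unramified Hecke algebra, which acts on each $r_\pi$ as the projector for the first two roots. These are the only two roots whose product lies in $\zeta^2k_0^\times$. Under $\x$, the element $e$ becomes the projector of $r\oplus r^{c,\vee}\epsilon^{-3}$ onto $r$.

Suppose $w\nmid p$. Since $q_wS_w$ reduces into $\zeta^2k_0^\times$, the first two roots belong to $\pi_2$. As $q_w\equiv1\bmod p$, no root in the first pair differs from one in the second by a power of $q_w$. Thus $\pi_{\bar w}$ is irreducibly induced from $\pi_1\boxtimes\pi_2$. It follows that $er_\pi$ is a direct summand of $r_\pi|_{G_{F_w}}$, with Frobenius-semisimple Weil--Deligne representation $\mathrm{rec}^T(\pi_2)$.

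The assertions in (3) now hold for $er_\pi$. They are identities in $\widetilde B_N$, so they hold for $r$. If $K_w$ is maximal, then $\tr(g(\sigma-1)e)=0$ in $\widetilde B_N$ for all $g\in G_F$ and $\sigma\in I_{F_w}$. Since $r$ is irreducible, this gives $r(\sigma)=1$, which is (2).

Suppose $w\mid p$. Then $r_\pi|_{G_{F_w}}$ is semistable with labelled weights $\{0,1,2,3\}$, and two of its slopes add up to the valuation of $q_w$. So its Newton and Hodge polygons meet in the middle. By \cite[Lemma~3.1.3]{CN}, those two Frobenius eigenvalues belong to a subrepresentation with weights $\{0,1\}$. Its determinant is $\epsilon^{-1}$ times the unramified character with value $S_w$, so it equals $er_\pi$.

Choose $g_1,\dots,g_4\in\Gamma$ whose images under $r$ span the matrix algebra, and represent them by sequences in $G_F$. Let $\Gamma^\flat$ be the free profinite product of $G_{F_w}$ and four copies of $\widehat\Z$. It acts on $er_\pi$, with the new generators acting as $eg_ie$. These operators are integral with unit determinant. The traces and determinants of all words lie in $\widetilde B_N$, and under $\x$ they become those of $r$.

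Thus, in the deformation space of determinants of $\Gamma^\flat$, the point $r$ is absolutely irreducible and lies in the Zariski closure of the points $er_\pi$. On the absolutely irreducible locus, the condition that the restriction to $G_{F_w}$ lie in the closure of the semistable locus is closed, by descent along the $\PGL_2$-torsor. So $r$ satisfies it. Undoing the twist gives (1). \qed

\section{Automorphy lifting}

\subsection{Patching complexes of unbounded rank}\label{sec:mult}
Given positive integers $a_N$, let $\bM$ be the quotient of $\prod_NM_{a_N}(\cO)$ by the sequences tending to zero. It is $\varpi$-adically complete and $\cO$-flat, and the limit of the matrix traces is a trace $\bM\to\cO$. For a power series ring $\cP=\cO[[x_1,\dots,x_n]]$, put $\bM_\cP=\bM[[x_1,\dots,x_n]]$. It is flat over $\cP$. For a finite $\cP$-module $H$ we have
\begin{equation}\label{eq:tensor}
\bM_\cP\otimes_\cP H=\varprojlim_j\bM\otimes_\cO H/\m_\cP^jH.
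\end{equation}

Consider a sequence of complexes of free $\cP/\m_\cP^{j_N}$-modules, with $j_N\to\infty$, of ranks at most $a_N$ and in a fixed range of degrees. It defines a perfect complex over $\bM_\cP$, and sequences of maps and homotopies pass to this limit. The constant module of rank one gives a projective module with endomorphism ring $\cP$. A complex which is homotopy equivalent to one built from finitely many copies of this module is \emph{of finite size}.

For a $\cP$-algebra $\cP'$, a perfect complex over $\bM_\cP\otimes_\cP\cP'$ has a \emph{rank} in $\cP'$. It is the alternating sum of the traces of idempotents defining the terms. It is additive in triangles and commutes with base change. We need three observations.
\begin{enumerate}
\item[(a)] Over $\bM\otimes E'$, with $E'/E$ finite, ranks lie in $\Z_p$. Indeed, by Newton's method an idempotent is represented by a bounded sequence of idempotent matrices, and these have integer traces.
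\item[(b)] Ranks are killed by any derivation of the ring that commutes with the trace. Indeed, for an idempotent $e$ we have $\partial e=e\,\partial e+\partial e\,e$ and $e\,\partial e\,e=0$.
\item[(c)] Suppose that $\cP'$ is Noetherian and an ideal $J\subset\cP'$ acts nilpotently on the complex in the derived category. Then the complex lies in the thick subcategory generated by the modules $\bM_\cP\otimes_\cP H$, for $H$ finite over $\cP'/J$. Indeed, it is a summand of its tensor product with the Koszul complex on high powers of generators of $J$.
\end{enumerate}

Let $\cC$ be perfect over $\bM_\cP$. We say that it is \emph{supported on $V(J)$ near} a prime $z$ if $J$ acts nilpotently on $\cC\otimes\cP_z$. For a closed point $z$ of $\Spec\cP[1/p]$, write $\cC_z/y$ for the tensor product of $\cC\otimes\widehat\cP_z$ with the Koszul complex on a sequence $y$.

\begin{prop}\label{prop:mult}
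Let $\p$ be a prime of $\cP$ of characteristic $0$, such that $\cC$ is supported on $V(\p)$ near $\p$. There is a number $m(\cC,\p)\in\Z_p$ with the following properties.
\begin{enumerate}
\item Let $z$ be a regular closed point of $V(\p)[1/p]$ near which $\cC$ is supported on $V(\p)$. Let $y$ be a sequence in $\widehat\cP_z$ giving a system of parameters of $V(\p)$ at $z$. Then $\cC_z/y$ is perfect over $\bM\otimes\kappa(z)$, of rank
\[\len(\widehat\cP_z/(\p,y))\cdot m(\cC,\p).\]
\item For $z$ as in (1), suppose that $\cC\otimes\kappa(z)$ is of finite size and lies in degrees $[a,a+\mathrm{ht}\,\p]$ for some $a$. Then $m(\cC,\p)\ne0$ if and only if $\cC\otimes\kappa(z)\ne0$.
\item Let $\p_1,\dots,\p_s$ be primes of characteristic $0$ and the same dimension $D$. Let $\q\ni\varpi$ be a prime of dimension $D-1$ containing them. Suppose that $\cC$ and $\cC'$ are supported on $\bigcup V(\p_i)$ near $\q$, and that $\cC/\varpi\simeq\cC'/\varpi$. Then
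\[\sum_i m(\cC,\p_i)\len(\cP_\q/(\p_i,\varpi))=\sum_i m(\cC',\p_i)\len(\cP_\q/(\p_i,\varpi)).\]
\end{enumerate}
\end{prop}
\begin{proof}
Fix $z$ as in (1), with residue field $\kappa$. Write $\widehat\cP_z=\kappa[[t,u]]$, where the variables $u$ generate $\p$. Perfectness follows from (c). Over $\kappa[s][[t,u]]$, the tensor product of $\cC$ with the Koszul complex on $y(t,su)$ is supported on $t=u=0$. By (c) it is perfect over $\bM\otimes\kappa[s]$, and by (b) its rank is independent of $s$. So we may replace $y$ by $y(t,0)$. Filtering $\kappa[[t]]/(y)$ by copies of $\kappa$, we find
\[\rk(\cC_z/y)=\len(\widehat\cP_z/(\p,y))\cdot m(z),\qquad\text{where } m(z)=\rk(\cC_z/t)\in\Z_p.\]
In particular, $m(z)$ does not depend on the coordinates.

We show that it does not depend on $z$. Choose a power series ring $B\to\cP$ over $\cO$ which is a Noether normalization of $\cP/\p$. Perturbing its variables by multiples of $\varpi$, we can make it \'etale at any given $z$. Choose $g\notin\p$, divisible by $p$, such that $B'=(\cP/\p)[1/g]$ is \'etale over $B$ and $\p$ acts nilpotently on $\cC[1/g]$. We can keep $g(z)\ne0$.

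The $\p$-adic completion of $\cP[1/g]$ is a $B'$-algebra. By (c) and \eqref{eq:tensor}, the base change of $\cC$ to this completion is perfect over $\bM_B\otimes_BB'$. Its rank is an element of the domain $B'$, whose value at each closed point $z'$ is $m(z')$. By (b) its derivatives vanish, so it is the constant $m(z)$. Any two of the open sets $\Spec B'$ meet. Hence $m(z)$ is independent of $z$. We call it $m(\cC,\p)$, and (1) is proved.

(2) Pass to the complete ring $(\bM\otimes\kappa)[[t,u]]$. Contractible summands lift from the quotient by $(t,u)$. So $\cC$ becomes a complex of finite size, given by a minimal complex $\mathcal F$ of finite free $\kappa[[t,u]]$-modules in degrees $[a,a+\mathrm{ht}\,\p]$. The complex $\mathcal F/t$ over $\kappa[[u]]$ has cohomology of finite length, and its length is at most $\dim\kappa[[u]]$. By the acyclicity lemma its cohomology lies in one degree. Its Euler characteristic $m(\cC,\p)$ is therefore zero only if $\mathcal F=0$.

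(3) Put $J=\bigcap\p_i$ and choose a Noether normalization $B\to\cP$ of $\cP/J$. Let $\Omega$ be the completion of $B_{(\varpi)}$. The ring $\widehat\cP_\q/J$ is a direct factor of $(\cP/J)\otimes_B\Omega$. So $\cC\otimes\widehat\cP_\q$ is perfect over $\bM_B\otimes_B\Omega$, by (c) and \eqref{eq:tensor}.

Its rank in $\Omega$ depends only on $\cC/\varpi$. Indeed, the trace extends to the $\varpi$-adic completion of $\bM_B\otimes_B\Omega$, and reduction modulo $\varpi$ is injective on $K_0$ of that completion.

After inverting $p$, the complex splits according to the points of $\Spec(\widehat\cP_\q/J)[1/p]$. The summand at a point above $\p_i$ is a base change of the complex used to define $m(\cC,\p_i)$. So it has rank $m(\cC,\p_i)$ over the residue field of that point. The total rank is thus
\[\sum_im(\cC,\p_i)\rk_\Omega(\widehat\cP_\q/\p_i)=[\kappa(\q):\Omega/\varpi]\sum_im(\cC,\p_i)\len(\cP_\q/(\p_i,\varpi)).\]
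The same formula holds for $\cC'$, which proves (3).
\end{proof}

\subsection{The proof of Theorem~\ref{thm:lifting}}\leavevmode

\emph{Step 1: base change.} For admissible representations, automorphy is insensitive to solvable CM base change \cite[Proposition~6.5.13]{ACC}. Adjoin enough $p$-power roots of unity to obtain Hypothesis~\ref{hyp}(1). Then make solvable CM extensions linearly disjoint from $F(\rhobar,\zeta_{p^\infty})$, with prescribed completions, as at the end of \cite[\S5]{CN}. We can arrange that the $\rho_i$ are semistable at $p$ and unipotently ramified elsewhere, and that the automorphic representation $\pi_1$ attached to $\rho_1$ has Iwahori-fixed vectors everywhere.

Let $R$ be the set of places away from $p$ where $\rho_1$, $\rho_2$ or $\pi_1$ ramifies. The same base changes give the conditions of Hypothesis~\ref{hyp} at $R$ and $p$. For the degree condition use an extension in which $p$ splits, and for (4) adjoin imaginary quadratic fields. By Chebotarev's theorem, choose $w_0$ and $\ell$ as in the hypothesis, such that both $\rho_i(\Frob_{v_0})$ have distinct eigenvalues for some $v_0\mid\ell$.

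Each $\rho_i$ is good. Indeed, $\rho_i$ and $\rho_i^{c,\vee}\epsilon^{-3}$ have weights $1$ and $5$, so the Satake parameters at $\ell$ are generic. By Lemma~\ref{lem:local}, $\rho_i$ defines a regular point of $Z^1$. It lies on a component $Z^1_{\tau,\eta_i}$, with the same $\tau$ for $i=1,2$.

\emph{Step 2: auxiliary primes.} By Lemma~\ref{lem:smooth}, choose a set $Q_0$ of regular primes such that $R_S\to R_{Q_0}$ is regular at $\rho_1$ and $\rho_2$, and all $\rho_i(\phi_q)$ have distinct eigenvalues. The preimage of $Z^1$ in $\Spec R_{Q_0}$ is then regular at $\rho_i$. The ratio $u$ of the eigenvalues of $\Frob_{v_0}$ is part of a system of local coordinates there.

Choose finite extensions $E_1,E_2$ of $E$ of different degrees. By the implicit function theorem, this preimage has $E_i$-points $r_i$ arbitrarily close to $\rho_i$ with $\Q_p((\log u)^2)=E_i$. We take $r_i$ close enough to have the following properties. It lies on the same component as $\rho_i$, it is good, its projective image is Zariski dense, and the regularity statements above hold at $r_i$.

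The $\Q_p$-Lie algebra of the projective image of $r_i$ spans $\mathfrak{pgl}_2$. So it is a form of $\mathfrak{pgl}_2$ over a subfield of $E_i$. Its Killing form shows that this subfield contains $(\log u)^2$, so the Lie algebra is $\mathfrak{pgl}_2(E_i)$. The two Lie algebras are simple and not isomorphic, so the joint projective image is open in the product. Taking commutators gives \eqref{eq:big}. Enlarge $\cO$, and take $Q$ and $\mathcal U$ from Theorem~\ref{thm:irreducible}.

Let $R_Q^\ps$ be the quotient of $R^\ps_\Sigma$ classifying determinants of $\Gamma_Q$ with $\det=\epsilon^{-1}$ on inertia at $S$. The conditions $Z_v^{\chi,\mathrm{alg}}$ descend to a reduced closed subscheme $\cZ_Q^\chi$ of the absolutely irreducible locus in $\Spec R_Q^\ps$.

Shrink $\mathcal U$ to the good points at which $r(\phi_q)$ has distinct eigenvalues for all $q\in Q_b\cup Q_t$. There the decorations are \'etale over the representation. So $\mathcal U\to\Spec R^\ps_Q$ is regular, of relative dimension $4|T|+3$. The preimages of $\cZ_Q^\chi$ and $Z^\chi$ in $\mathcal U$ coincide. Hence the components of $\cZ_Q^\chi$ which meet the image of $\mathcal U$ have characteristic $0$, and their closures have dimension
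\begin{equation}\label{eq:dim}
(1+4|S|+2f)+\delta_Q-(4|T|+3)=2|Q|+2-2f.
\end{equation}
Moreover, $\cZ_Q^1$ is regular at $r_i$. The same statements hold for $Q_0$, at both $\rho_i$ and $r_i$.

\emph{Step 3: the complexes.} Let $K_N$ be Iwahori at $S_p\cup R\cup\{w_0\}\cup Q_N$ and maximal elsewhere. Choose $j_N\to\infty$ so that the norms of the places in $Q_N$ are $1$ modulo $p^{h+j_N}$. Put
\[V_N=(\cO/\varpi^{j_N})\big[(\Z/p^{j_N})^{2|Q|}\big].\]
At $q\in Q$, let the Iwahori subgroup act on $V_N$ through its two diagonal entries. Normalize this so that the diamond operators attached to $\sigma_q$ act on cohomology as the standard generators $\delta_{q,1},\delta_{q,2}$. At $v\in R$, let it act through $\chi_v\otimes\chi_v^{-1}$. Stabilizers act trivially on $V_N$, because their $p$-parts have exponent dividing $p^h$. So $C(K_N,V_N)$ is a perfect complex of $V_N$-modules, in degrees $[0,d-1]$. We localize it at the maximal ideal of the unramified Hecke algebra given by $\rhobar$.

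Choose finitely many $g_j\in\Gamma_{Q\cup Q^c}$ whose traces and determinants topologically generate $R_\Sigma^\ps$. Include enough elements of the closed commutator subgroup to witness the first condition of goodness at every good point. Represent each $g_j$ by Frobenius elements at primes $v_{j,N}\notin\Sigma_N$. For the commutators, take these primes to satisfy Lemma~\ref{lem:eis}(2) at each of the finitely many levels used below. Let
\[\cP=\cO[[s_q,s_q'\ (q\in Q),\ y_1,\dots,y_n]].\]
The $y$'s act as the operators $T_v$ and $q_vS_v$ at the primes $v_{j,N}$, minus constants lifting their residual values. The variables $s_q$ and $s'_q$ act as $\delta_{q,1}+\delta_{q,2}-2$ and $\delta_{q,1}\delta_{q,2}-1$. The matching traces and determinants of $g_j$ and $\sigma_q$ define a surjection $\cP\to R_Q^\ps$.

The Koszul resolution in the $y$'s makes our localized complex perfect over $V_N[[y]]$. Also, $\cO[[\Z_p^2]]$ is free of rank $2$ over $\cO[[s_q,s_q']]$. So \S\ref{sec:mult} gives perfect complexes $\cC_Q^\chi$ over $\bM_\cP$, for a suitable sequence $(a_N)$, and
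\[\cC_Q^\chi/\varpi\simeq\cC_Q^1/\varpi.\]
We define complexes for subsets of $Q$ in the same way, with the same variables $y$.

We claim that \emph{$\cC_Q^\chi$ is supported on $\cZ_Q^\chi$ near every good point $z$}. Let $\mathcal A_N$ be the $\cP$-algebra generated by the Hecke operators in the derived endomorphisms of the $N$th complex. Let $\mathcal A$ be their product, modulo sequences tending to zero $\m_\cP$-adically. It acts on $\cC_Q^\chi$. A minimal prime $\p\subset z$ of $\ker(\cP\to\mathcal A)$ lifts to a prime $\x$ of $\mathcal A$. The cohomology is not negligible for $\x$, because an operator which kills it is nilpotent of bounded order in $\mathcal A_N$.

Since $z$ is good, one of the chosen commutators gives $T_v-2\notin\x$. Apply Lemma~\ref{lem:eis}(2) and the Hochschild--Serre spectral sequence. They show that the cohomology is not negligible at the neat level obtained by using $\Iw_1$ at $Q\cup R\cup\{w_0\}$. Here the diamond operators take the values prescribed by $V_N$.

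At neat level, the unramified Hecke algebra carries a determinant unramified outside $\Sigma_N\setminus S_\ell$, modulo a nilpotent ideal of bounded exponent \cite[Theorem~5.4.1]{Sch}. By the choice of the $g_j$, these determinants converge to one with values in $\cP/\p$, so $\x$ is as in Section~4. This determinant is good because it specializes to that of $z$.

Now apply Theorem~\ref{thm:lgc} at each $w\in\Sigma\setminus S_\ell$. It shows that the determinant is unramified at $Q^c$, satisfies the local conditions at $S$, and gives $s_q$ and $s_q'$ their intended values. So $\p\in\cZ_Q^\chi$, and the claim follows.

\emph{Step 4: removing auxiliary primes.} Let $z$ be a good point of characteristic $0$ which is unramified at $q\in Q$, and at which $\phi_q$ has distinct eigenvalues. We claim that, near $z$,
\begin{equation}\label{eq:slice}
\cC_Q^1/(s_q,s_q')\text{ is an iterated extension of four copies of }\cC^1_{Q\setminus\{q\}}.
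\end{equation}
Filtering the coefficients shows that it is an extension of two copies of the complex $\cC_\Iw$ with Iwahori level and trivial coefficients at $q$. We have degeneracy maps $\alpha:(\cC^1_{Q\setminus\{q\}})^{2}\to\cC_\Iw$, and trace maps $\beta$ in the other direction. In the limit, the matrix $\beta\alpha$ has determinant $4-T_q^2/S_q$. This is invertible near $z$, as $\phi_q$ has distinct eigenvalues.

Let $e$ be the trace to maximal level followed by pullback, and let $e'$ be its Atkin--Lehner conjugate. The operator $U_q$ is a product of $e-1$ and the Atkin--Lehner element. Hence, up to interchanging $e$ and $e'$,
\[1-U_q^2/S_q=e+e'-ee'.\]
The right side factors through $\alpha$. Apply Theorem~\ref{thm:lgc}(3) to $\cC_\Iw$, as in Step~3. At every prime of its Hecke algebra lying over a prime contained in $z$, the operator $U_q$ is one of two distinct eigenvalues with product $S_q$. So the left side is invertible near $z$. Thus $\alpha$ is an isomorphism near $z$, which proves \eqref{eq:slice}. The same argument applies to any subset of $Q$.

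When no auxiliary primes remain, the level is independent of $N$. So $\cC^1_\emptyset$ is of finite size. After inverting $p$ it computes the localized cohomology $H^*(X_K,E)$, with the $y$'s acting through traces and determinants. Eigensystems with irreducible Galois representation are cuspidal, and cuspidal cohomology lies in degrees $[f,3f-1]$ \cite[\S2.4]{ACC}. So the fibre of $\cC_\emptyset^1$ at $\rho_i$ lies in an interval of length $n+2f-1$. It is non-zero exactly when $\rho_i$ is automorphic of level $K$.

By \eqref{eq:slice}, the same is true of the fibre of $\cC_{Q_0}^1$ at $\rho_i$. Let $\p_i^0$ be the component of $\cZ^1_{Q_0}$ through $\rho_i$ and $r_i$. By \eqref{eq:dim} it has height $n+2f-1$ in the power series ring for $Q_0$. Proposition~\ref{prop:mult}(2) now shows that $m(\cC^1_{Q_0},\p_i^0)\ne0$ if and only if $\rho_i$ is automorphic of level $K$.

Let $\p_i$ be the component of $\cZ_Q^1$ through $r_i$. Near $r_i$, the equations $s_q=s_q'=0$ for $q\in Q\setminus Q_0$ cut out $\cZ_{Q_0}^1$ set-theoretically. This is because a unipotent matrix which commutes with a regular semisimple one is trivial. Together with local coordinates on $\cZ_{Q_0}^1$, these equations form a system of parameters. Proposition~\ref{prop:mult}(1) and \eqref{eq:slice} show that $m(\cC_Q^1,\p_i)$ is a positive rational multiple of $m(\cC_{Q_0}^1,\p_i^0)$. We conclude that
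\begin{equation}\label{eq:criterion}
\rho_i\text{ is automorphic of level }K\iff m(\cC_Q^1,\p_i)\ne0.
\end{equation}

\emph{Step 5: Ihara avoidance.} Fix a non-trivial $\chi$. Let $\fa$ be a generic point of $Z^1$, of $Z^\chi$, or of their common special fibre. By Theorem~\ref{thm:irreducible}, the space $\Spec R_Q/\fa R_Q$ has a unique generic point $\tilde\fa$. It is non-degenerate, and by flatness it dominates $\Spec\Lambda_Q/\fa\Lambda_Q$.

So at $\tilde\fa$ the elements $\phi_q$, for $q\in Q_b\cup Q_t$, have distinct eigenvalues. The Frobenius eigenvalues at the places above $\ell$ are algebraically independent. It follows that $\Theta_1$ does not vanish and that the projective image is infinite. Thus $\tilde\fa$ is good, and lies in the smaller open set $\mathcal U$.

Each component of $Z^1$ or $Z^\chi$ therefore determines a component of $\cZ^1_Q$ or $\cZ_Q^\chi$. Let $m_{\tau,\eta}$ and $m_\tau$ be the multiplicities of $\cC_Q^1$ and $\cC_Q^\chi$ along these. The morphisms from $\mathcal U$ to $\Spec R_S$ and $\Spec R_Q^\ps$ are both regular. So on $\mathcal U$, the pullback of $\sum m_{\tau,\eta}[Z^1_{\tau,\eta}]$ equals the pullback of $\sum_\p m(\cC_Q^1,\p)[\p]$. The same holds for $\chi$.

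Flat pullback of cycles commutes with intersection with $\varpi=0$. Apply Proposition~\ref{prop:mult}(3) at the image of $\tilde\fa$, for each $\fa$ of characteristic $p$. It shows that $\sum m_{\tau,\eta}[Z^1_{\tau,\eta}]$ and $\sum m_\tau[Z^\chi_\tau]$ have the same intersection with $\varpi=0$.

Since $\rho_1$ is automorphic of level $K$, \eqref{eq:criterion} gives $m_{\tau,\eta_1}\ne0$. By Lemma~\ref{lem:local}(2) we get $m_\tau\ne0$, and then $m_{\tau,\eta_2}\ne0$. By \eqref{eq:criterion}, $\rho_2$ is automorphic. \qed

\section{Modularity of abelian varieties over CM fields}

Let $A$ be balanced of $\GL_2$-type, without complex multiplication over $\overline F$. Then each $\rho_\lambda$ is admissible. Irreducibility on open subgroups follows from Faltings' theorems, the Hodge--Tate weights from balancedness, and purity from the theory of semistable reduction. If one $\rho_\lambda$ is automorphic, then $A$ is modular, since conjugates of regular algebraic cuspidal representations under $\mathrm{Aut}(\C)$ are again automorphic. Modularity can be checked after solvable CM base change.

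\subsection{Residual modularity}
The following is the $2$--$5$ switch of Shepherd-Barron--Taylor, with local conditions. Put $\mathfrak o=\Z[(1+\sqrt5)/2]$.

\begin{prop}\label{prop:seed}
Let $F$ be an imaginary CM field containing $\sqrt5$. Let $\rhobar_0:G_F\to\SL_2(\F_4)$ be continuous and trivial at the places above $2$. Prescribe a type at each of these places, and a finite extension $F^{\mathrm{avoid}}/F$.

Then there are a solvable CM extension $F'/F$, linearly disjoint from $F^{\mathrm{avoid}}$, and a modular abelian surface $B/F'$ with real multiplication by $\mathfrak o$ and without complex multiplication. It satisfies $B[2]\simeq\rhobar_0|_{G_{F'}}$, and its $2$-adic representation has the prescribed types.
\end{prop}
\begin{proof}
Consider principally polarized abelian surfaces with real multiplication by $\mathfrak o$ and a symplectic level $2$ structure. Their coarse moduli space is birational to the Clebsch cubic $\sum x_i=\sum x_i^3=0$ in $\mathbb P^4$, with $\SL_2(\F_4)\simeq A_5$ permuting the coordinates \cite{SBT}. Over $\Q(\sqrt5)$, this cubic is an equivariant blow-up of the projective plane of a three-dimensional representation of $A_5$. By Hilbert~90, its twist $Y$ by $\rhobar_0$ is rational over $F$. We shrink $Y$ to an open subset of $\mathbb P^2$ over which the moduli stack is a $\{\pm1\}$-gerbe.

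Suppose that $\rhobar_0$ is trivial at $v$, and that $E_v/F_v$ is an elliptic curve with rational $2$-torsion. Then $E_v\otimes\mathfrak o$ is a point of the twisted stack. Since the stack is smooth, we can deform this point into $Y$. We obtain a non-empty open subset of $Y(F_v)$ whose points lift to abelian surfaces with the same potential reduction type and the same $\sqrt5$-torsion as $E_v\otimes\mathfrak o$. We do this at the following places.
\begin{itemize}
\item At $v\mid2$, use the Legendre curve with parameter $2$, $16$ or $32$, according to the prescribed type. These have potentially supersingular, ordinary and multiplicative reduction respectively.
\item At one odd place, use a Legendre curve with multiplicative reduction.
\item Choose a large prime $\ell\equiv1\bmod5$ which splits completely in $F(\rhobar_0)$. At all $v\mid\ell$, use a curve with good reduction whose Frobenius trace is $\ell+1$ modulo $4$ and $0$ modulo $5$. Such a curve exists by Deuring's theorem, and after an isogeny it has rational $2$-torsion. Frobenius has distinct eigenvalues on its $5$-torsion.
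\end{itemize}
Weak approximation gives a point of $Y(F)$ in all these open sets. The obstruction to lifting it to the stack lies in $\mathrm{Br}(F)[2]$ and is trivial above $\ell$. It is killed by a quadratic CM extension $F'$, split above $\ell$ and linearly disjoint from $F^{\mathrm{avoid}}$. This gives $B/F'$. It has potentially toric reduction somewhere, so it has no complex multiplication.

It remains to show that $B$ is modular. The representation $B[\sqrt5]$ takes values in $\GL_2(\F_5)$ and has cyclotomic determinant. By the choice of $\ell$, it is decomposed generic in the sense of \cite{CN}. For any such representation, \cite[Proposition~6.1.5]{CN} provides a solvable CM extension $F''$, linearly disjoint from a given finite extension, and a modular elliptic curve $E/F''$ without complex multiplication whose $5$-torsion is the given representation. The reduction types of $E$ above $5$ can be prescribed.

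We take $F''$ disjoint from $F'(B[\sqrt5])$, and prescribe the types of the $\sqrt5$-adic representation of $B$. The residual image of $G_{F''(\zeta_5)}$ contains a non-scalar element of order prime to $5$, hence so does that of $G_{F''(\zeta_{5^\infty})}$. Theorem~\ref{thm:lifting} with $p=5$ shows that $B$ is modular over $F''$, hence over $F'$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $A$ has no complex multiplication, and that $F$ is imaginary and contains $\sqrt5$. Let $\lambda\mid p$ be a prime of $M$ above the given prime of small norm. The projective image of $\rho_\lambda$ has semisimple Lie algebra, so the image of $G_{F(\zeta_{p^\infty})}$ is open in it. After adjoining $p$-power roots of unity to $F$, we may assume that the two images coincide.

In case (1), the adjoint traces of $\rho_\lambda$ lie in $M_{0,\lambda}$. A Zariski dense subgroup of $\PGL_2$ lies in the rational points of a form of $\PGL_2$ over its field of adjoint traces \cite{Vin}. A ramified quadratic extension splits this form. After one more ramified quadratic extension, every compact subgroup fixes a vertex of the tree. So the projective image lies in $\PGL_2(L)$ and fixes a vertex, for a local field $L$ whose residue field is contained in $\F_4$. In case (2), take $L=M_\lambda$.

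The projective image does not fix the whole tree. Choose a fixed vertex with a neighbour which is not fixed. It gives a stable lattice whose reduction $\rhobar$ is non-scalar on $G_{F(\zeta_{p^\infty})}$. All later extensions of $F$ are taken linearly disjoint from $F(\rhobar,\zeta_{p^\infty})$, which amounts to disjointness from a finite subextension. In particular, we may assume that $\rhobar$ is trivial at the places above $p$.

In case (1), the projective image of $\rhobar$ lies in $\PGL_2(\F_4)=\SL_2(\F_4)$. So $\rhobar=\bar\theta\otimes\rhobar_0$, with $\rhobar_0$ valued in $\SL_2(\F_4)$ and hence self-dual. Take $B$ from Proposition~\ref{prop:seed}, with the types of $\rho_\lambda$. Let $\rho_1$ be the twist of $H^1(B_{\overline F},\Z_2)$ by the Teichm\"uller lift of $\bar\theta$. Theorem~\ref{thm:lifting} with $p=2$ shows that $\rho_\lambda$ is automorphic. In particular, every elliptic curve over a CM field is modular.

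In case (2), we have $\det\rho_\lambda=\epsilon^{-1}$, since $A$ has an $M$-linear polarization. The twist of the modular curve $X(p)$ by $\rhobar^\vee$ is a projective line, for $p=3$ or $5$ (see \cite{SBT} and \cite[\S9]{AKT}). After a further base change, each $F_v$ with $v\mid p$ carries elliptic curves of all three types with rational $p$-torsion. Weak approximation then gives an elliptic curve $E/F$ with $E[p]\simeq\rhobar^\vee$, with the same types as $\rho_\lambda$, and with non-integral $j$-invariant. It is modular by case (1), and Theorem~\ref{thm:lifting} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surfaces}]
Here $[M_0:\Q]\le2$, so every prime of $M_0$ above $2$ has norm $2$ or $4$. If $A$ is balanced, apply Theorem~\ref{thm:general}. Otherwise $M$ is imaginary quadratic and acts on the Lie algebra through a single embedding. Then $A$ is geometrically isogenous to the square of an elliptic curve with complex multiplication.
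\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Fcurves}]
We may assume that $E$ has no complex multiplication. We use Ribet's construction \cite[\S6]{Rib}, whose only input about the base field is Tate's theorem that $H^2(G_F,\overline\Q^\times)=0$ for the trivial action. It gives $A/F$ of $\GL_2$-type which is geometrically isogenous to a power of $E$.

Then $H^1(A)\simeq H^1(E)\otimes_\Q M$, so $A$ is balanced. Each element of $G_F$ acts on $p$-adic cohomology as an element of $\GL_2(\Q_p)$ times a scalar in $M^\times$, so $M_0=\Q$. By Theorem~\ref{thm:general}, $A$ is modular. Over $F'$, the representation $\rho_\lambda$ is a twist of $H^1(E)$ by a character of finite order. Langlands' solvable base change and a twist give the cuspidal representation attached to $E$.
\end{proof}

\end{document}
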